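\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\tor}{\mathbb T}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
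\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title[Rigidity of symmetric and normal homogeneous spaces]{Scalar curvature rigidity of symmetric and normal homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Llarull's theorem for distance-non-increasing maps to an arbitrary compact normal homogeneous space, with no spin assumption and no condition on the Euler characteristic. We also prove Gromov's conjecture that all compact symmetric spaces, including all compact Lie groups, are area extremal. The first proof uses weighted scalar curvature and almost Riemannian submersions from Euclidean cubes of large dimension. The second uses a multi-parameter family of Dirac operators.
\end{abstract}
\maketitle

\section{Introduction}

A Riemannian manifold is extremal for scalar curvature if its metric and its scalar curvature cannot be increased at the same time. The two basic examples are the flat torus, by Schoen--Yau \cite{SY79} and Gromov--Lawson \cite{GL80}, and the round sphere, by Llarull \cite{Llarull}. Wang--Wang--Xie \cite{WWX} recently showed that these two rigidity theorems survive for $L^\infty$-metrics with singularities of codimension three, assuming a spin structure in the case of the sphere. Two more basic questions lie behind such results, and they arise already for smooth metrics. Which model spaces are rigid? And is the spin condition needed? This paper answers both questions, for distance-non-increasing maps, in the class of compact symmetric spaces and in the larger class of normal homogeneous spaces.

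Throughout, metrics and maps are smooth, and $R(g)$ is the scalar curvature of $g$. A closed manifold $(N,h)$ is \emph{area extremal} if every metric $g$ on $N$ with $\wedge^2g\geq\wedge^2h$ and $R(g)\geq R(h)$ has $R(g)=R(h)$. Gromov proposed the following; see \cite{Dozen,Four}.

\begin{conjecture}[Gromov]\label{conj}
Every compact Riemannian symmetric space is area extremal, and those with positive Ricci curvature are rigid.
\end{conjecture}

Min-Oo \cite{MinOo} treated Hermitian symmetric spaces. Goette--Semmelmann \cite{GS} proved area extremality under spin maps for targets with nonnegative curvature operator and non-zero Euler characteristic. For a homogeneous space $G/K$ the last condition means $\rk G=\rk K$. The same paper and Goette's work \cite{Goette} on normal homogeneous spaces cover further cases with $\rk G-\rk K\leq1$. These results leave out the simple Lie groups of rank at least two, and spaces such as $SU(m)/SO(m)$ for $m\geq5$ and $E_6/F_4$. For Lie groups, Sun--Dai \cite{SunDai} proved rigidity among left-invariant metrics. Without a spin assumption, Llarull's theorem for distance-non-increasing maps to the sphere was proved in dimension four by Cecchini--Wang--Xie--Zhu \cite{CWXZ}, and in all dimensions by Wang--Wang--Xie--Zhu \cite{WWXZ}.

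A \emph{normal homogeneous space} is a quotient $G/K$ of a compact connected Lie group with a bi-invariant metric by a closed subgroup, with the quotient metric. Every compact symmetric space is of this form. We say that a map has \emph{non-zero degree} if the manifolds are oriented and its degree is non-zero, or if its degree modulo two is non-zero. Our main result is the following.

\begin{theorem}\label{A}
Let $(N^n,h)$ be a closed connected manifold finitely covered by a normal homogeneous space. Let $(M^n,g)$ be a closed connected manifold and $\Phi\colon M\to N$ a distance-non-increasing map of non-zero degree. If $R(g)\geq R(h)$, then $R(g)=R(h)$. If in addition $\Ric_h>0$, then $\Phi$ is a Riemannian covering.
\end{theorem}

Nothing is assumed about spin structures or ranks, and the curvature operator of $h$ may have negative eigenvalues. For spin maps to symmetric spaces, it is enough to control areas.

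\begin{theorem}\label{B}
Let $(N^n,h)$ be an oriented compact symmetric space and $(M^n,g)$ a closed connected oriented manifold. Let $\Phi\colon M\to N$ be an area-non-increasing map of non-zero degree with $w_2(M)=\Phi^*w_2(N)$. If $R(g)\geq R(h)$, then $R(g)=R(h)$. If in addition $\Ric_h>0$ and $n\geq3$, then $\Phi$ is a Riemannian covering.
\end{theorem}

\begin{corollary}\label{C}
Conjecture \ref{conj} holds. More precisely, let $(N^n,h)$ be a compact symmetric space, and let $g$ be a metric on $N$ with $\wedge^2g\geq\wedge^2h$ and $R(g)\geq R(h)$. Then $R(g)=R(h)$. If $\Ric_h>0$, then $g$ is isometric to $h$, and $g=h$ when $n\geq3$.
\end{corollary}

Both theorems follow from sharp inequalities that hold for every map of non-zero degree; see Theorems \ref{thm:nonspin} and \ref{thm:spin}. We do not know whether the spin condition in Theorem \ref{B} can be dropped, and we do not treat singular metrics here.

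The main new ingredient is a way to deduce the extremality of a positively curved space from that of a flat one. Terng--Thorbergsson \cite{TT} showed that parallel transport is a Riemannian submersion from the Hilbert space $L^2([0,1],\fg)$ onto $G$. Its fibers are minimal in a regularized sense \cite{KT}. We construct finite-dimensional approximations of this map, defined on Euclidean cubes, and pull them back by $\Phi$. Any excess of scalar curvature on $M$ becomes an excess on the fiber product, which then violates Gromov's cube inequality. The two sides of that inequality diverge with the dimension of the cube, so it is essential that its constant is sharp. We derive the form of the cube inequality that we need from the spectral width theorem of OpenAI \cite{OpenAI}.

Theorem \ref{B} and Corollary \ref{C} are independent of \cite{OpenAI} and use only classical index theory. The curvature estimate is of the type found in \cite{GS,Listing}. What is new is the choice of twisting bundles, which depend on $\rk G-\rk K$ parameters. One parameter was used for odd-dimensional spheres in \cite{LSW}, and Lusztig's family \cite{Lusztig} plays the same role for tori.

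Section 2 contains the cube inequality, and Section 3 the construction of the submersions. Section 4 combines the two to prove the inequality behind Theorem \ref{A}. Section 5 proves the inequality behind Theorem \ref{B}. The equality cases are discussed in Section 6. A lemma on graphs used in Section 2 is proved in the appendix.

\section{Weighted scalar curvature and the cube inequality}

In this section we establish a spectral form of the cube inequality. For a continuous function $V$ on a Riemannian manifold $(X,g)$ without boundary, set
\[
\lambda_1(g,V)=\inf\Big\{\int_X4|\nabla\psi|^2+(R(g)-V)\psi^2\ \Big|\ \psi\in C_c^\infty(X),\ \int_X\psi^2=1\Big\}.
\]

\begin{proposition}\label{prop:cube}
Let $(X^d,g)$ be a manifold without boundary, $d\geq4$. Let $x=(x_1,\dots,x_d)\colon X\to(-a,a)^d$ be a proper map of non-zero degree with $|dx_i|\leq\ell$ for all $i$. Then
\[
\lambda_1(g,0)\leq d\,\pi^2\ell^2/a^2.
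\]
\end{proposition}

Equality holds for the Euclidean cube. The cube inequality is due to Gromov \cite{Four}; see \cite{WXY} for spin manifolds and \cite{BiZhu} for dimension descent in all dimensions. We include a proof of the version above, based on the following result.

\begin{theorem}[{\cite[Theorem 1.1]{OpenAI}}]\label{thm:width}
Let $(X^d,g)$ be a complete connected manifold without boundary, with $d\geq4$ and $\lambda_1(g,0)\geq\delta>0$. Then there is a continuous map from $X$ to a simplicial complex of dimension at most $d-2$ whose fibers have diameter at most $C_d/\sqrt\delta$.
\end{theorem}

For a smooth measure $m=e^{-\phi}dV_g$, define the weighted scalar curvature
\[
R(g,m)=R(g)+2\Delta\phi-|\nabla\phi|^2 .
\]
This is the quantity $R_{1,\phi}(g)$ of \cite{WWX}. If $m=w^2dV_g$, then $R(g,m)=R(g)-4\Delta w/w$. Hence $R(g,m)\geq\delta$ implies $\lambda_1(g,0)\geq\delta$. The next lemma blows up the metric in one direction at a sharp cost. Its proof is deferred to the appendix.

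\begin{lemma}\label{lem:graph}
Let $(X,g)$ be a possibly incomplete manifold without boundary, with a smooth positive measure $m$. Let $v\in C^\infty(X)$ satisfy $|dv|\leq1$, and let $0<b<b'$. Then there is a continuous function $f\colon X\to[-\infty,\infty]$ such that
\begin{itemize}
\item[(1)] $f=\pm\infty$ on $\{\pm v\geq b'\}$;
\item[(2)] on the open set $\{|f|<\infty\}$, the function $f$ is smooth and
\[
R(g+df^2,m)\geq R(g,m)-\pi^2/b^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cube}]
By scaling we may take $\ell=1$. Suppose that $\lambda:=\lambda_1(g,0)>d\pi^2/a^2$. Choose $b<b'<a'<a$ with $\delta:=\lambda-d\pi^2/b^2>0$. Take a relatively compact smooth domain containing $x^{-1}([-a',a']^d)$, and let $w>0$ be a first Dirichlet eigenfunction of $-4\Delta+R(g)$ on each of its components. The measure $m=w^2dV_g$ satisfies $R(g,m)\geq\lambda$ on $X_0=x^{-1}((-a',a')^d)$.

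Apply Lemma \ref{lem:graph} to $v=x_1,\dots,x_d$ in turn. This is allowed because the metric only increases. We obtain functions $f_i\colon X_{i-1}\to[-\infty,\infty]$ and open sets $X_i=\{|f_i|<\infty\}$. By induction, the map
\[
(f_1,\dots,f_i,x_{i+1},\dots,x_d)\colon X_i\to\R^i\times(-a',a')^{d-i}
\]
is proper and has the same degree as $x$. Indeed, properness follows from the continuity of $f_i$ and from $X_i\subset\{|x_i|<b'\}$. The linear homotopy from $x_i$ to $\tanh f_i$ has no zeros where $|x_i|\geq b'$, so it preserves the degree over the origin.

Thus $f=(f_1,\dots,f_d)\colon X_d\to\R^d$ is proper and is $1$-Lipschitz for the metric $g'=g+\sum df_i^2$. In particular $g'$ is complete. Moreover $R(g',m)\geq\delta$. Replace $X_d$ by a component on which $f$ has non-zero degree, and put $C=C_d/\sqrt\delta$. By Theorem \ref{thm:width}, the compact set $Y=\{|f|\leq C+3\}$ has a finite open cover $\{U_\alpha\}$ of multiplicity at most $d-1$ by sets of diameter at most $C+1$. Choose points $p_\alpha\in U_\alpha$ and a subordinate partition of unity $\{\rho_\alpha\}$. The map $f'=\sum\rho_\alpha f(p_\alpha)$ satisfies $|f'-f|\leq C+1$, so it has non-zero degree over every point of the unit ball. But its image lies in finitely many simplices of dimension at most $d-2$. This is a contradiction.
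\end{proof}

\section{Almost Riemannian submersions from Euclidean cubes}\label{sec:sub}

In this section $N=G/K$ is a normal homogeneous space with base point $o$. Write $\fg=\fk\oplus\fp$ orthogonally and identify $\fp=T_oN$. The unnormalized sectional curvature $\mathcal K(u,w)=\langle R(u,w)w,u\rangle$ is given by
\begin{equation}\label{eq:sec}
\mathcal K(u,w)=|[u,w]_\fk|^2+\tfrac14|[u,w]_\fp|^2,\qquad u,w\in\fp;
\end{equation}
see \cite[Chapter 7]{Besse}.

Let $q=\dim G$. Take an orthonormal basis $E_1,\dots,E_q$ of $\fg$, and extend it periodically by $E_{j+q}=E_j$. For $a>0$ and an integer $k$, put
\[
d=kq,\qquad\varepsilon=k^{-1/2},\qquad Q=(-a,a)^d,
\]
and give $Q$ the Euclidean metric. Define
\[
\Pi\colon Q\to N,\qquad\Pi(x)=\exp(\varepsilon x_1E_1)\cdots\exp(\varepsilon x_dE_d)\cdot o .
\]
The symbol $o(1)$ denotes a quantity that tends to zero uniformly on $Q$ as $k\to\infty$, with $a$ fixed.

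We shall see that $\Pi$ is a submersion for large $k$. Let $\cV=\ker d\Pi$ and $\cH=\cV^\perp$, and let $\tilde u\in\cH$ be the lift of a vector $u\in TN$. Denote by $\II$ the second fundamental form of the fibers and by $H=\tr\II$ their mean curvature vector. Set
\[
\II_w=\langle\II,\tilde w\rangle,\qquad A(u,w)=\tfrac12[\tilde u,\tilde w]^{\cV}.
\]

\begin{proposition}\label{prop:sub}
We have $|d\Pi(\partial_j)|\leq\varepsilon$ and $d\Pi\,d\Pi^*=\mathrm{Id}+o(1)$. Moreover $|H|=o(1)$, and for all unit vectors $u,w$,
\[
|\II_w|^2=\tfrac13\Ric_h(w,w)+o(1),\qquad|A(u,w)|^2=\tfrac13\mathcal K(u,w)+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: First derivatives.} Fix $x\in Q$. Let $\gamma_j$ be the product of the first $j$ exponentials in $\Pi(x)$, and put $v_j=\Ad(\gamma_d^{-1}\gamma_j)E_j$. Then
\begin{equation}\label{eq:recenter}
\gamma_d^{-1}\,\Pi(x+z)=\exp(\varepsilon z_1v_1)\cdots\exp(\varepsilon z_dv_d)\cdot o .
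\end{equation}
Since $\gamma_d^{-1}$ acts isometrically, we may compute with the right-hand side at $z=0$. The $v_j$ are unit vectors, and any $q$ consecutive ones lie within $O(a\varepsilon)$ of an orthonormal basis. With $t_j=j/d$, it follows that
\begin{equation}\label{eq:riemann}
\varepsilon^2\sum_{i\leq j}v_i\otimes v_i=t_j\,\mathrm{Id}_\fg+o(1),
\end{equation}
uniformly in $j$. Summation by parts then gives
\begin{equation}\label{eq:riemann2}
\varepsilon^2\sum_{j}\varphi(t_j)\,v_j\otimes v_j=\Big(\int_0^1\varphi\Big)\mathrm{Id}_\fg+o(1)
\end{equation}
for each polynomial $\varphi$. Since $d\Pi(\partial_j)=\varepsilon(v_j)_\fp$, we obtain the first two assertions. Put $\Gamma=d\Pi\,d\Pi^*$. Then
\begin{equation}\label{eq:lift}
\tilde u=\varepsilon\sum_j\langle v_j,\Gamma^{-1}u\rangle\,\partial_j .
\end{equation}

\emph{Step 2: Second derivatives.} The Killing field generated by $v\in\fg$ has covariant derivative $[v_\fk,u]+\frac12[v_\fp,u]_\fp$ at $o$ in the direction $u\in\fp$. Therefore \eqref{eq:recenter} gives, for $i\leq j$,
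\[
\nabla d\Pi(\partial_i,\partial_j)=\varepsilon^2\,b(v_i,v_j),\qquad b(v,v')=[v_\fk,v'_\fp]+\tfrac12[v_\fp,v'_\fp]_\fp .
\]
For a unit vector $w\in\fp$, write
\[
b_w(v,v')=\langle b(v,v'),w\rangle=\langle v_\fk+\tfrac12v_\fp,[v'_\fp,w]\rangle .
\]
The bilinear form $b_w$ has trace zero. By \eqref{eq:sec}, its Hilbert--Schmidt norm satisfies $|b_w|^2=\Ric_h(w,w)$. Consider the symmetric form $B_w=\langle\nabla d\Pi,\Gamma^{-1}w\rangle$ on $\R^d$. By \eqref{eq:riemann} and \eqref{eq:riemann2},
\begin{equation}\label{eq:B1}
\tr B_w=o(1),\qquad|B_w|^2=2\Big(\int_0^1t\,dt\Big)|b_w|^2+o(1)=\Ric_h(w,w)+o(1).
\end{equation}
Next insert \eqref{eq:lift} into $B_w$, and sum separately over $i\leq j$ and $i>j$. This gives
\begin{align}
B_w(\tilde u,\partial_j)&=\varepsilon\big(t_j\,b_w(u,v_j)+(1-t_j)\,b_w(v_j,u)+o(1)\big)\notag\\
&=\varepsilon\big(\big\langle v_j,\ (1-t_j)[u,w]_\fk+(\tfrac12-t_j)[u,w]_\fp\big\rangle+o(1)\big).\label{eq:B2}
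\end{align}
Now $\int_0^1(1-t)^2dt=\frac13$, $\int_0^1(\frac12-t)^2dt=\frac1{12}$ and $\int_0^1(\frac12-t)\,dt=0$. So \eqref{eq:riemann2} and \eqref{eq:sec} yield
\begin{equation}\label{eq:B3}
|B_w(\tilde u,\cdot)|^2=\tfrac13\mathcal K(u,w)+o(1),\qquad B_w|_{\cH\times\cH}=o(1).
\end{equation}

\emph{Step 3: The geometry of the fibers.} Let $Y$ be a vertical field and $Z$ any vector. Differentiating $d\Pi(Y)=0$ gives $\langle\nabla_ZY,\tilde w\rangle=-B_w(Z,Y)$. Hence
\[
\II_w=-B_w|_{\cV\times\cV},\qquad\langle A(u,w),Y\rangle=\tfrac12\big(B_w(\tilde u,Y)-B_u(\tilde w,Y)\big).
\]
The lifts of an orthonormal basis of $\fp$ form a basis of $\cH$ that is orthonormal up to $o(1)$. So \eqref{eq:B1} and \eqref{eq:B3} give $|H|=o(1)$ and
\[
|\II_w|^2=|B_w|^2-2\big|B_w|_{\cH\times\cV}\big|^2+o(1)=\big(1-\tfrac23\big)\Ric_h(w,w)+o(1).
\]
Finally, the main term of \eqref{eq:B2} is antisymmetric in $u$ and $w$. The formula for $A$ therefore follows from \eqref{eq:B3}.
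\end{proof}

The fibers have bounded codimension and are almost minimal. As a result, their Dirichlet spectrum begins almost as high as that of the cube.

\begin{lemma}\label{lem:fiber}
Let $\theta=1-4\varepsilon^2$. For large $k$, every fiber $F$ of $\Pi$ and every $\Psi\in C_c^\infty(F)$ satisfy
\[
\int_F4|\nabla\Psi|^2\geq\Big(\theta^2\,\frac{d\pi^2}{a^2}-o(1)\Big)\int_F\Psi^2 .
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:sub}, $|\partial_j^{\cH}|\leq2\varepsilon$, so $|\nabla^Fx_j|^2\geq\theta$. Let $\kappa=\pi/2a$ and $w=\prod_j\cos^\theta(\kappa x_j)$. Let $Z$ be the $\cH$-component of the Euclidean gradient of $\log w$. Then
\begin{align*}
\Delta_F\log w&=-\theta\kappa^2\sum_j\sec^2(\kappa x_j)\,|\nabla^Fx_j|^2+\langle H,Z\rangle,\\
|\nabla^F\log w|^2&=\theta^2\kappa^2\sum_j\tan^2(\kappa x_j)-|Z|^2 .
\end{align*}
Adding these gives
\[
-\frac{\Delta_Fw}{w}\geq\theta^2\kappa^2d+|Z|^2-\langle H,Z\rangle\geq\theta^2\kappa^2d-\tfrac14|H|^2 .
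\]
Since $w>0$ on $F$ and $|H|=o(1)$, the lemma follows.
\end{proof}

\section{Extremality without the spin condition}

For a map $\Phi\colon(M,g)\to(N,h)$ and a $g$-orthonormal basis $\{e_i\}$, define
\[
\Ric_\Phi=\sum_i\Ric_h(d\Phi\,e_i,d\Phi\,e_i),\qquad\mathcal K_\Phi=\sum_{i,j}\mathcal K(d\Phi\,e_i,d\Phi\,e_j).
\]
Both functions equal $R(h)$ when $\Phi$ is a local isometry. In particular, the following inequality is sharp.

\begin{theorem}\label{thm:nonspin}
Let $M$ and $N$ be as in Theorem \ref{A}, and let $\Phi\colon M\to N$ be any map of non-zero degree. Then
\[
\lambda_1(g,V)\leq0,\qquad\text{where }V=\tfrac13\big(R(h)+\Ric_\Phi+\mathcal K_\Phi\big).
\]
\end{theorem}

\begin{proof}
The number $\lambda_1(g,V)$ is unchanged on finite covers, because the positive first eigenfunction lifts. So we may assume that $N=G/K$. We use the notation of Section \ref{sec:sub}, with $k$ large.

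\emph{Step 1: The fiber product.} Since $\Pi$ is a submersion,
\[
X=\{(p,x)\in M\times Q:\Phi(p)=\Pi(x)\}
\]
is a manifold of dimension $d$. It is oriented if $M$ and $N$ are. The projection $x\colon X\to Q$ is proper. The points of $Q$ lying over a regular value of $\Phi$ are regular values of $x$, so $x$ has the same degree as $\Phi$.

A tangent vector to $X$ is a pair $(e,\xi)$ with $d\Phi(e)=d\Pi(\xi)$. Define a metric on $X$ by
\[
|(e,\xi)|^2_{\bar g}=|e|_g^2+|\xi^{\cV}|^2 .
\]
Then $X\to M$ is a Riemannian submersion onto an open set. Its fiber $F_p$ is isometric to $\Pi^{-1}(\Phi(p))$, and the horizontal lift of $e$ is $\hat e=(e,\widetilde{d\Phi\,e})$. By \eqref{eq:lift},
\[
|dx_j|^2_{\bar g}\leq1+C\varepsilon^2,\qquad C=4\max_M\sum_i|d\Phi\,e_i|^2 .
\]
Proposition \ref{prop:cube} therefore gives
\begin{equation}\label{eq:upper}
\lambda_1(\bar g,0)\leq(1+C\varepsilon^2)\,\frac{d\pi^2}{a^2}.
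\end{equation}

\emph{Step 2: The scalar curvature of $\bar g$.} The horizontal distribution and the fiber metrics of $X$ are pulled back from $Q$. Hence the second fundamental form of $F_p$ in the direction $\hat e$ is $\II_{d\Phi\,e}$, and the integrability tensor is $A(d\Phi\,\cdot,d\Phi\,\cdot)$. Let $\mathbf n$ be the mean curvature vector of the fibers in $(X,\bar g)$. O'Neill's formula \cite[9.37]{Besse} reads
\[
R(\bar g)=R(g)+R(F_p)-\sum_i|\II_{d\Phi\,e_i}|^2-\sum_{i,j}|A(d\Phi\,e_i,d\Phi\,e_j)|^2+|\mathbf n|^2+2\Div\mathbf n .
\]
The Gauss equation in $Q$ and Proposition \ref{prop:sub} give
\[
R(F_p)=|H|^2-|\II|^2=-\tfrac13R(h)+o(1).
\]
Applying Proposition \ref{prop:sub} to the two sums as well, we find
\begin{equation}\label{eq:scal}
R(\bar g)=R(g)-V+|\mathbf n|^2+2\Div\mathbf n+o(1).
\end{equation}

\emph{Step 3: A lower bound for $\lambda_1(\bar g,0)$.} Let $\Psi\in C_c^\infty(X)$, and split its gradient into horizontal and vertical parts, $\nabla\Psi=\nabla'\Psi+\nabla''\Psi$. Define $\psi\geq0$ on $M$ by $\psi(p)^2=\int_{F_p}\Psi^2$. The first variation formula gives
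\[
d(\psi^2)(e)=\int_{F_p}\Psi\,\langle2\nabla'\Psi-\Psi\mathbf n,\hat e\rangle .
\]
By the Cauchy--Schwarz inequality and integration by parts, $\psi\in W^{1,2}(M)$ and
\[
\int_M4|\nabla\psi|^2\leq\int_X|2\nabla'\Psi-\Psi\mathbf n|^2=\int_X4|\nabla'\Psi|^2+\big(|\mathbf n|^2+2\Div\mathbf n\big)\Psi^2 .
\]
We combine this with \eqref{eq:scal} and apply Lemma \ref{lem:fiber} to $\nabla''\Psi$. The result is
\[
\int_X4|\nabla\Psi|^2+R(\bar g)\Psi^2\geq\int_M4|\nabla\psi|^2+\Big(R(g)-V+\theta^2\frac{d\pi^2}{a^2}-o(1)\Big)\psi^2 .
\]
Since $\int_X\Psi^2=\int_M\psi^2$, we conclude that
\begin{equation}\label{eq:lower}
\lambda_1(\bar g,0)\geq\lambda_1(g,V)+\theta^2\,\frac{d\pi^2}{a^2}-o(1).
\end{equation}

Now compare \eqref{eq:upper} with \eqref{eq:lower}. We have $\theta^2\geq1-8\varepsilon^2$ and $d\varepsilon^2=q$, so the divergent terms cancel and
\[
\lambda_1(g,V)\leq(C+8)\,\frac{q\pi^2}{a^2}+o(1).
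\]
The constant $C$ depends on neither $k$ nor $a$. Let first $k\to\infty$ and then $a\to\infty$.
\end{proof}

\section{Area extremality of symmetric spaces}

For spin maps to symmetric spaces, the term $\Ric_\Phi$ can be eliminated.

\begin{theorem}\label{thm:spin}
Let $M$ and $N$ be as in Theorem \ref{B}, and let $\Phi\colon M\to N$ be any map of non-zero degree with $w_2(M)=\Phi^*w_2(N)$. Then
\[
\lambda_1\Big(g,\sqrt{R(h)\,\mathcal K_\Phi}\Big)\leq0 .
\]
\end{theorem}

After passing to finite covers, we may assume that $N=N_0\times\tor^l$ is a Riemannian product with $N_0=G/K$ simply connected. Here $G$ is compact and simply connected, and $K$ is the connected fixed group of an involution $\sigma$. We extend the metric on $\fp$ to an inner product on $\fg=\fk\oplus\fp$ that is invariant under $\Ad G$ and $\sigma$.

\subsection{The twisting bundles}
Let $\ft$ be a Cartan subalgebra of $\fk$. Its centralizer is a Cartan subalgebra of $\fg$, and we choose positive roots for $\fg$ and $\fk$ by means of a $\fg$-regular element of $\ft$. The involution $\sigma$ then permutes the fundamental weights of $G$. Exactly $r=\rk G-\rk K$ of its orbits have two elements. Let $\omega_1,\dots,\omega_r$ represent these orbits, and let $V_1,\dots,V_r$ be the corresponding representations of $G$.

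The restriction of a weight $\lambda$ to $\ft$ is $\bar\lambda=\frac12(\lambda+\sigma\lambda)$. Let $\rho_G$ and $\rho_K$ be the half sums of positive roots, and define
\begin{equation}\label{eq:xi}
\xi=\rho_G-\sum_{i=1}^r\bar\omega_i\in\ft^* .
\end{equation}
Every fundamental weight occurs in $\xi$ with coefficient $1$ or $\frac12$. So $\xi$ is strictly dominant for $G$.

Let $\mathcal W$ be the group of elements of the Weyl group of $G$ that commute with $\sigma$. It acts on $\ft$ as a reflection group, whose mirrors are the kernels of the restricted roots, and it contains the Weyl group $\mathcal W_K$ of $K$. The elements $w\in\mathcal W$ for which $w\xi$ is $K$-dominant form a set $\mathcal W^1$ of representatives of $\mathcal W_K\backslash\mathcal W$.

The spin representation $S$ of $\fk$ on the spinors of $\fp$ has a constituent of highest weight $\rho_G-\rho_K$. For $w\in\mathcal W^1$, the weight $w\xi$ is strictly $K$-dominant and is the restriction of an integral weight of $G$. Hence $w\xi-\rho_K$ is the highest weight of an irreducible unitary $\fk$-module $U_w$, and $S\otimes U_w$ integrates to $K$. Thus $U_w$ defines a bundle with connection on $N_0$ locally, with the same sign ambiguity as the spinor bundle. Since $w_2(M)=\Phi^*w_2(N)$, the tensor product of $\Phi^*U_w$ with the spinors of $M$ is globally defined.

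Write the Maurer--Cartan form of $G$ as $\vartheta_\fk+\vartheta_\fp$. The canonical connection $\vartheta_\fk$ on $G\to N_0$ has curvature $\Omega(u,u')=-[u,u']$. For $t\in[-1,1]$, the form $\vartheta_\fk+t\vartheta_\fp$ defines a unitary connection on $G\times_KV_i$ with curvature
\[
(1-t^2)\,\Omega .
\]
These connections are trivial for $t=\pm1$, with parallel trivializations $[\gamma,v]\mapsto\gamma v$ and $[\gamma,v]\mapsto\sigma(\gamma)v$. We reparametrize $t$ to be constant near the ends and glue the two ends by these trivializations. This gives a bundle $\mathbf V_i$ with connection on $N_0\times S^1$.

Let $\mathbf L\to\tor^l\times\widehat\tor^l$ be the Poincar\'e line bundle, whose connection is flat along each copy of $\tor^l$. Put $T=(S^1)^r\times\widehat\tor^l$, and define on $N\times T$
\[
\mathbf E_w=U_w\otimes\mathbf V_1\otimes\dots\otimes\mathbf V_r\otimes\mathbf L,\qquad w\in\mathcal W^1,
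\]
where $\mathbf V_i$ uses the $i$-th circle. Since $\dim N_0\equiv r$ modulo two, $M\times T$ has even dimension. Let $D_w$ be its Dirac operator twisted by $(\Phi\times\mathrm{id})^*\mathbf E_w$.

\subsection{The index}
We need two classical facts about cohomology with real coefficients. Let $P\subset H^*(G)$ be the space of primitive classes, and let $P^-$ be the $(-1)$-eigenspace of $\sigma^*$ in $P$.
\begin{itemize}
\item[(a)] The odd Chern characters of the fundamental representations, regarded as maps from $G$ to unitary groups, form a basis of $P$ \cite{Atiyah,Hodgkin}.
\item[(b)] There is an isomorphism of algebras $H^*(N_0)\cong\mathcal A\otimes\Lambda P^-$, under which the pullback to $G$ is the projection onto $\Lambda P^-$ \cite[Chapters X and XI]{GHV}. Here $\mathcal A$ is the algebra of characteristic classes of $G\to N_0$. It is the quotient of $\R[\ft]^{\mathcal W_K}$ by the ideal generated by the restrictions of the $G$-invariant polynomials without constant term. Every $\mathcal W$-invariant polynomial on $\ft$ is the restriction of a $G$-invariant one; see \cite[Section 6]{Springer}.
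\end{itemize}

\begin{lemma}\label{lem:index}
The index of $D_w$ is non-zero for some $w\in\mathcal W^1$.
\end{lemma}

\begin{proof}
The Weyl character formula gives
\[
\alpha:=\sum_{w\in\mathcal W^1}\det(w)\ch U_w=\frac{\sum_{w\in\mathcal W}\det(w)\,e^{w\xi}}{\sum_{w\in\mathcal W_K}\det(w)\,e^{w\rho_K}}\in\mathcal A .
\]
Let $\delta$ and $\delta_K$ be the basic anti-invariant polynomials of $\mathcal W$ and $\mathcal W_K$. Since $\xi$ is regular, the numerator is a non-zero multiple of $\delta$ plus terms of higher degree. So the lowest term of $\alpha$ is a non-zero multiple of $\delta/\delta_K$.

By (b), $\mathcal A$ is the $\mathcal W_K$-invariant part of the coinvariant algebra of $\mathcal W$. Multiplication by $\delta_K$ embeds it in that algebra, whose top degree is spanned by $\delta$. Therefore $\delta/\delta_K$ spans the top degree of $\mathcal A$. Consequently $\alpha$ is a non-zero element of top degree in $\mathcal A$.

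Next let $y_i=\int_{S^1}\ch\mathbf V_i$. Up to sign, this is the pullback of the odd Chern character $\beta_i$ of $V_i$ under the map $\gamma K\mapsto\gamma\sigma(\gamma)^{-1}$. As $\beta_i$ is primitive, the pullback of $y_i$ to $G$ is $\pm(\beta_i-\sigma^*\beta_i)$. By (a), these $r$ classes form a basis of $P^-$. The class $\alpha$ annihilates the elements of positive degree in $\mathcal A$. So by (b), $\alpha\,y_1\cdots y_r$ is a non-zero class of top degree on $N_0$.

Finally, $\int_{\widehat\tor^l}\ch\mathbf L$ is a non-zero class of top degree on $\tor^l$. Hence $\eta=\int_T\sum_w\det(w)\ch\mathbf E_w$ is a non-zero class in $H^n(N)$. The Atiyah--Singer theorem gives
\[
\sum_{w\in\mathcal W^1}\det(w)\operatorname{ind}D_w=\int_M\widehat A(M)\,\Phi^*\eta=\deg\Phi\int_N\eta\neq0 .\qedhere
\]
\end{proof}

\subsection{The curvature estimate}
Let $\{Z_a\}$ be an orthonormal basis of $\fk$, and write $\Omega=\sum\Omega^aZ_a$. Then $\mathcal K(u,u')=\sum_a\Omega^a(u,u')^2$. The curvature of $\mathbf E_w$ along $N$ is $\sum_a\Omega^a\otimes Y_a$, where
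\[
Y_a=Z_a|_{U_w}+\sum_{i=1}^rs_i\,Z_a|_{V_i},\qquad s_i=1-t_i^2\in[0,1].
\]
Denote Clifford multiplication by $c$. The Bianchi identity gives $\sum_a\Omega^a\wedge\Omega^a=0$. Therefore
\begin{equation}\label{eq:cliff}
-\sum_ac(\Phi^*\Omega^a)^2=\sum_a|\Phi^*\Omega^a|^2=\tfrac12\mathcal K_\Phi .
\end{equation}
The element $Z_a$ acts on $S$ by $\pm\frac12c(\Omega^a)$. So the same computation shows that the Casimir operator of $\fk$ on $S$ equals $R(h)/8$. Evaluating it on the constituent of highest weight $\rho_G-\rho_K$ gives Parthasarathy's identity \cite{Partha},
\begin{equation}\label{eq:partha}
|\rho_G|^2-|\rho_K|^2=\tfrac18R(h).
\end{equation}

\begin{lemma}\label{lem:casimir}
For every $v\in U_w\otimes V_1\otimes\dots\otimes V_r$ and every $s\in[0,1]^r$,
\[
\sum_a|Y_av|^2\leq\tfrac18R(h)\,|v|^2 .
\]
\end{lemma}

\begin{proof}
The left side is convex in $s$, so we may assume that $s$ is the indicator function of a set $I\subset\{1,\dots,r\}$. Then $-\sum Y_a^2$ is the Casimir operator of $\fk$ on $U_w\otimes\bigotimes_{i\in I}V_i$. Its eigenvalues are the numbers $|\nu+\rho_K|^2-|\rho_K|^2$, where $\nu$ runs over the highest weights of the constituents. Each such $\nu$ satisfies
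\[
\nu+\rho_K=w\Big(\xi+\sum_{i\in I}\bar\lambda_i\Big)
\]
for some weights $\lambda_i$ of $V_i$, because the weights of $V_i$ are invariant under $w$.

The inner product of weights of two irreducible representations is at most that of their highest weights. Hence $\langle\bar\lambda_i,\bar\lambda_j\rangle\leq\langle\bar\omega_i,\bar\omega_j\rangle$. Since $\xi$ is dominant, also $\langle\xi,\bar\lambda_i\rangle\leq\langle\xi,\bar\omega_i\rangle$. Dominant weights have nonnegative inner products, so \eqref{eq:xi} gives
\[
|\nu+\rho_K|^2\leq\Big|\xi+\sum_{i\in I}\bar\omega_i\Big|^2\leq|\rho_G|^2 .
\]
The lemma now follows from \eqref{eq:partha}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
Give $M\times T$ the metric $g+L^2g_T$, where $g_T$ is flat and $L\geq1$. The Lichnerowicz formula reads
\[
D_w^2=\nabla^*\nabla+\tfrac14R(g)+\mathcal R+O(L^{-1}),\qquad\mathcal R=\sum_ac(\Phi^*\Omega^a)\otimes Y_a .
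\]
The error term comes from the components of the twisting curvature that involve $T$. The Cauchy--Schwarz inequality, \eqref{eq:cliff} and Lemma \ref{lem:casimir} give, pointwise,
\[
|\langle\mathcal R\psi,\psi\rangle|\leq\Big(\sum_a|c(\Phi^*\Omega^a)\psi|^2\Big)^{1/2}\Big(\sum_a|Y_a\psi|^2\Big)^{1/2}\leq\tfrac14\sqrt{R(h)\,\mathcal K_\Phi}\;|\psi|^2 .
\]
By Lemma \ref{lem:index}, for each $L$ there is a non-zero $\psi$ in the kernel of some $D_w$. Kato's inequality then yields
\[
0\geq\int_{M\times T}4\big|\nabla|\psi|\big|^2+\Big(R(g)-\sqrt{R(h)\,\mathcal K_\Phi}-O(L^{-1})\Big)|\psi|^2 .
\]
Thus $\lambda_1\big(g,\sqrt{R(h)\mathcal K_\Phi}\big)\leq O(L^{-1})$. Let $L\to\infty$.
\end{proof}

\section{Rigidity results}

We now deduce the results of the introduction. At a point of $M$, let $\mu_1\geq\dots\geq\mu_n\geq0$ be the singular values of $d\Phi$. Choose orthonormal bases with $d\Phi\,e_i=\mu_iu_i$, and put $\mathcal K_{ij}=\mathcal K(u_i,u_j)\geq0$. Then
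\begin{equation}\label{eq:sv}
\Ric_\Phi=\sum_i\mu_i^2\,\Ric_h(u_i,u_i),\qquad\mathcal K_\Phi=\sum_{i\neq j}\mu_i^2\mu_j^2\,\mathcal K_{ij}.
\end{equation}
Note also that if $R(g)\geq V$ and $\lambda_1(g,V)\leq0$ on a closed connected manifold, then $R(g)=V$.

\begin{proof}[Proof of Theorem \ref{A}]
Since $\mu_1\leq1$, \eqref{eq:sv} shows that $\Ric_\Phi\leq R(h)$ and $\mathcal K_\Phi\leq R(h)$. So the function $V$ of Theorem \ref{thm:nonspin} satisfies $V\leq R(h)\leq R(g)$. That theorem forces equality throughout, and in particular $\Ric_\Phi=R(h)$. If $\Ric_h>0$, this means that every $\mu_i$ equals $1$. Then $\Phi$ is a local isometry between closed manifolds, hence a Riemannian covering.
\end{proof}

\begin{remark}
The same proof applies to area-non-increasing maps with $\Ric_\Phi\leq R(h)$, and gives $R(g)=\mathcal K_\Phi=\Ric_\Phi=R(h)$. When $h$ is Einstein with positive scalar curvature, this condition says that $\sum\mu_i^2\leq n$.
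\end{remark}

\begin{proof}[Proof of Theorem \ref{B}]
Since $\mu_i\mu_j\leq1$ for $i\neq j$, we have $\mathcal K_\Phi\leq R(h)$. Theorem \ref{thm:spin} gives
\[
R(g)=R(h)=\sqrt{R(h)\,\mathcal K_\Phi}.
\]
Assume that $\Ric_h>0$ and $n\geq3$. Then $\mathcal K_\Phi=R(h)$, so $\mu_i\mu_j=1$ whenever $\mathcal K_{ij}>0$. If $\mu_1>1$, all other singular values are less than $1$. Hence $\mathcal K_{ij}=0$ for $i,j\geq2$, and $R(h)=2\Ric_h(u_1,u_1)$. This is impossible: $N$ is locally a product of Einstein factors of dimension at least two, and $n\geq3$, so $2\Ric_h<R(h)\,h$. Therefore $\mu_1\leq1$. For each $i$ there is a $j$ with $\mathcal K_{ij}>0$, and so every $\mu_i$ equals $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Apply Theorem \ref{B} to the identity map of an oriented finite cover of the form $N_0\times\tor^l$. The condition on $w_2$ holds trivially. It remains to consider $n=2$ with $\Ric_h>0$. In that case $g$ has the same constant curvature as $h$, so the two metrics are isometric.
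\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:graph}}

The method goes back to the use of Jang's equation by Schoen--Yau \cite{SY81}, and the tangent function is Gromov's choice for $\mu$-bubbles \cite{Four}. Steps 1 and 2 are close to the graph comparison and the angle estimate in \cite[Section 3]{OpenAI}.

\emph{Step 1: The curvature of a graph.} For a smooth function $f$, put
\[
W=\sqrt{1+|df|^2},\qquad Y=\nabla f/W,\qquad p=\Div_mY,
\]
where $\Div_m$ is the divergence with respect to $m=e^{-\phi}dV_g$. We claim that
\begin{equation}\label{eq:jang}
R(g+df^2,m)\geq R(g,m)+p^2+2Y(p).
\end{equation}
This is trivial in the interior of $\{df=0\}$. By continuity it suffices to prove it where $df\neq0$.

Let $\nu$ be the unit normal of the level sets $\Sigma$ of $f$, let $B$ be their second fundamental form, and put $\mathsf h=\Div_m\nu$. The Gauss equation and the variation of the mean curvature give
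\[
R(g,m)=R(g|_\Sigma,m/df)-\big|\nabla^\Sigma\log|df|\big|^2-|B|^2-\mathsf h^2-2\nu(\mathsf h).
\]
Here $m/df$ is the measure on $\Sigma$ obtained by disintegrating $m$. Set $\alpha=|df|/W$ and $\beta=1/W$, so that $\alpha^2+\beta^2=1$ and $Y=\alpha\nu$. When $g$ is replaced by $g+df^2$, the first term on the right is unchanged. The quantities $\nabla^\Sigma\log|df|$, $|B|$ and $\nu$ are multiplied by $\beta^2$, $\beta$ and $\beta$ respectively. For a function $c$, put
\begin{align*}
\mathcal E(c)&=\big(\Div_m(c\nu)\big)^2+2c\,\nu\big(\Div_m(c\nu)\big)\\
&=c^2\big(\mathsf h^2+2\nu(\mathsf h)\big)+2\nu(c^2)\,\mathsf h+\nu\nu(c^2)-(\nu c)^2 .
\end{align*}
Then
\[
R(g+df^2,m)-R(g,m)\geq\mathcal E(1)-\mathcal E(\beta)=\mathcal E(\alpha)+(\nu\alpha)^2+(\nu\beta)^2 ,
\]
which proves \eqref{eq:jang}.

Choose a smooth odd function $\tau$ with $\tau'>0$ and $|\tau|<(b'-b)/2$. Define $\mathsf P(z)=\frac\pi b\tan\frac{\pi z}{2b}$ for $|z|<b$, so that $\mathsf P^2-2\mathsf P'=-\pi^2/b^2$. Suppose that $f$ solves
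\begin{equation}\label{eq:pde}
\Div_mY=\mathsf P(z),\qquad z=\tau(f)-v\in(-b,b).
\end{equation}
Since $Y(f)\geq0$ and $|Y(v)|\leq1$, we have $Y(p)\geq-\mathsf P'(z)$. So \eqref{eq:jang} gives the inequality in (2). It remains to solve \eqref{eq:pde}.

\emph{Step 2: Local estimates.} Let $f$ solve \eqref{eq:pde} with $\tau$ replaced by $\tau_j(t)=\tau(t)+t/j$. The constants below depend only on the data near a given compact subset of $X\times\R$, and not on $j$.

On the graph $\Sigma_f\subset X\times\R$, with upward unit normal $\mathbf N$, the function $\Theta=1/W=\langle\mathbf N,\partial_t\rangle$ satisfies the Jacobi equation
\[
\Big(\Delta_{\Sigma_f,\phi}+|\II_{\Sigma_f}|^2+(\Ric+\nabla^2\phi)(\mathbf N,\mathbf N)\Big)\Theta=-\mathsf P'(z)\Big(\tau_j'-\Theta\,\mathbf N\big(\tau_j(t)-v\big)\Big),
\]
where $\Delta_{\Sigma_f,\phi}=\Delta_{\Sigma_f}-\nabla\phi\cdot\nabla^{\Sigma_f}$. Let $\zeta\geq0$ be a cutoff function on $X\times\R$, and let $\Lambda$ be the maximum of $\zeta/\Theta$ on $\Sigma_f$. If $\Lambda>0$, then at a maximum point
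\[
\Lambda\,\Delta_{\Sigma_f,\phi}\Theta\geq\Delta_{\Sigma_f,\phi}\zeta\geq-C(1+|p|).
\]
Multiply the Jacobi equation by $\Lambda$, and use $1+|p|\leq C\mathsf P'(z)$. This gives $\Lambda\tau_j'\leq C$ at that point. Hence $|df|$ is bounded on the part of the graph lying in any compact subset of $X\times\R$.

Next suppose that $|f|$ is bounded on a closed ball. Let $\zeta\in[0,1]$ be a cutoff function supported in its interior and equal to $1$ on a smaller ball. The function $z+2b\zeta$ attains its maximum at an interior point. At that point $f$ is touched from above by $\tau_j^{-1}(v-2b\zeta+\mathrm{const})$, whose first two derivatives there are bounded. Thus $\mathsf P(z)\leq C$ at that point. It follows that $z\leq b-\delta$ on the smaller ball, for some fixed $\delta>0$. In the same way $z\geq-b+\delta$.

So the equation is uniformly elliptic and stays away from the poles of $\mathsf P$ wherever $f$ is locally bounded. The De Giorgi--Nash and Schauder estimates \cite{GT} then bound all derivatives of $f$ there.

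\emph{Step 3: Existence.} First let $X$ be closed, and fix $j$. The condition $|z|<b$ bounds $f$, since $\tau_j$ maps $\R$ onto $\R$. Replace $v$ by $sv$ with $0\leq s\leq1$. For $s=0$, the function $f=0$ is a solution. The linearized operator has the negative zeroth-order coefficient $-\mathsf P'\tau_j'$, and Step 2 provides a priori estimates. The continuity method gives a solution for $s=1$. The bound $|dv|\leq1$ is not needed here.

In general, exhaust $X$ by compact smooth domains $X^{(j)}$. Embed a neighborhood of $X^{(j)}$ in a closed manifold, extend $g$, $m$ and $v$, and let $f_j$ be the solution for $\tau_j$. By Step 2, the truncations of the $f_j$ at any fixed height are locally uniformly Lipschitz. So a subsequence converges locally uniformly to a continuous function $f\colon X\to[-\infty,\infty]$. On $\{|f|<\infty\}$ the convergence is smooth and the limit solves \eqref{eq:pde}. Where $\pm v\geq b'$, the condition $|\tau_j(f_j)-v|<b$ forces $\pm f_j\geq j(b'-b)/2$. This proves (1) and completes the proof. \qed

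\end{document}
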